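\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\K{{\mathcal K}}
\def\A{{\mathcal A}}
\def\Stab{{\mathrm{Stab}}}

\title[Balanced one-relator groups]{All balanced one-relator groups have polynomial Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a one-relator group has a polynomially bounded Dehn function if and only if it contains no Baumslag--Solitar group $BS(m,n)$ with $|m|\ne|n|$. For one-relator groups without subgroups $BS(1,n)$, $|n|\ge2$, we find a condition on the subgroups $\Z^2$ that is equivalent to being residually hyperbolic. If the group is not relatively hyperbolic, it is equivalent to residual finiteness. The proofs use actions on trees and small cancellation theory.
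\end{abstract}

\maketitle

\section{Introduction}

The groups $BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle$ of \cite{BS} have been the standard source of bad behaviour among one-relator groups for sixty years. If $|m|\ne|n|$, they have exponential Dehn functions, and they are not residually finite unless $|m|=1$ or $|n|=1$ \cite{Me}. Sapir and \v Spakulov\'a \cite{SS} showed that failure of residual finiteness is rare: a random one-relator group with at least three generators is residually finite. By \cite{W2,Ag} the same holds for two generators. Two recent preprints \cite{OA1,OA2} go much further: every one-relator group without Baumslag--Solitar subgroups is hyperbolic and virtually special.

So the remaining questions concern groups that do have such subgroups. Call a torsion-free group \emph{balanced} if $gy^mg^{-1}=y^n$ with $y\ne1$ implies $|m|=|n|$. For one-relator groups this means that there is no subgroup $BS(m,n)$ with $|m|\neq|n|$; copies of $\Z^2$ are allowed. Balanced groups can still be complicated. Gardam and Woodhouse \cite{GW} found balanced one-relator groups with Dehn functions $n^{2\log_2(2p/q)}$ for all $p>q\ge1$, and some of these groups are not residually finite \cite{HWW}. Their work left open whether a balanced one-relator group can have a superpolynomial Dehn function. Our first theorem says that it cannot. All one-relator groups below are finitely generated.

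\begin{theorem}\label{dehn}
The Dehn function of a one-relator group is bounded by a polynomial if and only if the group contains no $BS(m,n)$ with $|m|\ne|n|$. Otherwise it is at least exponential.
\end{theorem}

By \cite{GW}, the degree of the polynomial cannot be bounded. One consequence is that a residually finite one-relator group either contains some $BS(1,n)$, $|n|\geq2$, or has a polynomial Dehn function. For general finitely presented groups, residual finiteness puts no fixed recursive bound on the Dehn function \cite{KMS}.

Our second theorem concerns finite quotients. A \emph{torus} is a subgroup isomorphic to $\Z^2$, and a \emph{plane} is a commensurability class of tori. A \emph{lattice system} in a group is a conjugation-equivariant choice of one torus $\Lambda_\tau$ in every plane $\tau$, such that $\Lambda_\tau\cap\Lambda_{\tau'}$ is always a direct summand of $\Lambda_\tau$. The peripheral subgroups in (4) are those of Theorem \ref{km} below.

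\begin{theorem}\label{rf}
Let $G$ be a torsion-free one-relator group containing no $BS(1,n)$ with $|n|\ge2$. The following are equivalent:
\begin{enumerate}
\item $G$ is residually hyperbolic;
\item $G$ is residually periodic;
\item $G$ has a lattice system;
\item the peripheral subgroups of $G$ are residually finite.
\end{enumerate}
If $G$ is not hyperbolic relative to proper subgroups, then it is residually finite if and only if it has a lattice system. The implication $(2)\Rightarrow(3)$ holds for every torsion-free one-relator group.
\end{theorem}

The starting point of both proofs is the structure theory of Kharlampovich and Miasnikov \cite{KM1,KM2}. These are recent preprints, and what we take from them is stated in Theorem \ref{km}. For Theorem \ref{dehn} we construct a concave, conjugation-invariant weight on abelian subgroups. It is suggested by the distortion estimates for snowflake groups \cite{BB,BBFS}. For Theorem \ref{rf} we glue finite quotients along tori, as Hempel did for 3-manifolds \cite{He}. We prescribe the orders of other elements by small cancellation theory \cite{DGO} and the theorems of Wise and Agol \cite{W2,Ag}. The closest earlier results are Wise's theorem on balanced graphs of free groups with cyclic edge groups \cite{W1} and the criterion of Hoda, Wise and Woodhouse for tubular groups \cite{HWW}. Lattice systems are an intrinsic version of their regulating tuples.

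Theorem \ref{rf} falls short of a classification of all residually finite one-relator groups. It does not cover groups containing $BS(1,n)$, $|n|\ge 2$. For groups with proper peripheral subgroups it produces hyperbolic quotients rather than finite ones, and hyperbolic groups need not be residually finite \cite{OA3}. We discuss this in the last section, where we also answer Question 4.2 of \cite{SS}.

\section{The structure of one-relator groups}

\subsection{The hierarchy}

Groups in this section are torsion-free. A \emph{class} is a commensurability class of infinite cyclic subgroups. A class \emph{lies in} a torus, or in its plane, if some member of the class is contained in the torus. It is \emph{branching} if it lies in two different planes. We write $V_c$ and $E_\tau$ for the stabilizers of a class $c$ and a plane $\tau$ under conjugation. A class is \emph{balanced} if the condition from the Introduction holds for generators $y$ of its members. A group is \emph{small} if it is $\Z$, $\Z^2$ or the Klein bottle group.

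A \emph{GBS group} $V$ is the fundamental group of a finite graph of infinite cyclic groups. We always fix a minimal Bass--Serre tree for it. The vertex stabilizers belong to one class, the \emph{fibre class}. Every torus in $V$ acts by translations on a line, with kernel in the fibre class. The stabilizer of the axis of a hyperbolic element is small. We use the following facts \cite{Le}.

\begin{itemize}
\item[(G1)] If the fibre class is balanced, then the kernel $Z$ of the action is infinite cyclic, $V/Z$ acts properly, and $V$ is virtually a direct product of a free group and a subgroup of $Z$.
\item[(G2)] If it is not balanced, then $V$ contains some $BS(m,n)$ with $|m|\ne|n|$, and $V$ is residually finite only if it is some $BS(1,n)$.
\end{itemize}

An action on a tree is \emph{acylindrical} if, for some $\kappa$, all segments of length $\kappa$ have trivial pointwise stabilizers.

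\begin{definition}
Let $\K$ be the smallest class of groups with the following two properties. It contains all GBS groups. It contains the fundamental group of every finite graph of groups with vertex groups in $\K$, small edge groups and acylindrical Bass--Serre tree.
\end{definition}

Thus $D\in\K$ comes with a finite hierarchy of splittings. The GBS groups at its bottom are called \emph{terminal}.

\begin{theorem}[Kharlampovich--Miasnikov]\label{km}
A torsion-free one-relator group is hyperbolic relative to a finite family of subgroups belonging to $\K$, called its peripheral subgroups. The family may be empty or consist of the whole group.
\end{theorem}

Relative hyperbolicity is \cite[Theorem A]{KM1}. The hierarchy is constructed in \cite[Sections 2--5]{KM2}. Its upper levels are splittings over infinite cyclic groups, in which fixed subtrees of nontrivial elements have diameter at most two (Proposition 4.1, Theorem 4.1 and Section 5 there). Its last level is a splitting with GBS vertex groups and small edge groups, for which $\kappa=5$ (Theorem 3.1 and Lemma 3.2 there).

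As in any torsion-free relatively hyperbolic group, the peripheral subgroups form a malnormal family. Every torus and every unbalanced class is conjugate into one of them, together with its commensurator.

\subsection{Commensurators}

\begin{lemma}\label{comm}
Let $D\in\K$.
\begin{itemize}
\item[(a)] For every class $c$, the group $V_c$ is small or is a conjugate of a terminal group with fibre class $c$. The latter holds if $c$ is branching or unbalanced.
\item[(b)] For every plane $\tau$, the group $E_\tau$ is small.
\item[(c)] Only finitely many conjugates of a given class lie in a given plane.
\end{itemize}
\end{lemma}

\begin{proof}
Consider one acylindrical splitting. If $c$ is hyperbolic, then $V_c$ acts faithfully on the axis and is cyclic. Otherwise the points fixed by members of $c$ form a $V_c$-invariant subtree of diameter less than $\kappa$, so $V_c$ fixes a vertex. A torus cannot act faithfully on a line, so it is elliptic. The points fixed by members of $\tau$ form a bounded subtree $T_\tau$, so $E_\tau$ fixes a vertex too. Descending to a terminal group gives (a) and (b).

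The tree $T_\tau$ is finite. Indeed, two of its edges in the same $D$-orbit are in the same $E_\tau$-orbit, and their stabilizers have finite index in $E_\tau$. If a branching class $c$ lies in $\tau$, then $V_c$ fixes a vertex of $T_\tau$, and $c$ is branching in that vertex group. In a GBS group only the fibre class can be branching. By induction, finitely many branching classes lie in $\tau$.

If $c$ is not branching, its conjugates lying in $\tau$ form at most one $E_\tau$-orbit, which is finite by (b).
\end{proof}

By (a) and (G2), a torsion-free one-relator group is balanced exactly when it contains no $BS(m,n)$ with $|m|\ne|n|$.

\subsection{Markings}\label{markings}

Let $D\in\K$ be balanced, and let $H$ be a group in its hierarchy. Let $T$ be the tree of $H$, which is acylindrical if $H$ is not terminal, and fix a vertex $o$. Put $Z=1$ if $H$ is not terminal. Otherwise let $Z$ be the kernel from (G1).

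A \emph{marking} of $H$ is a finite set of subgroups isomorphic to $\Z$ or $\Z^2$. A member without a fixed point preserves a unique line. Choose representatives $\ell_1,\dots,\ell_s$ of the orbits of these lines; their translates are the \emph{marked lines}. Let $A_j$ be $\Stab(\ell_j)$ if this group is abelian, and its torus of index two otherwise. Then $A_j$ contains $Z$ and is normal in $\Stab(\ell_j)$, and $A_j/Z$ acts properly on $\ell_j$. If $H$ is not terminal, $A_j$ is cyclic.

The associated \emph{standard marking} consists of the \emph{long} subgroups $A_j$ and the following \emph{short} ones. If $H$ is terminal, the only short subgroup is $Z$. Otherwise we conjugate the elliptic members into vertex groups, and add an abelian subgroup of finite index in each edge group. Every member of the original marking has a subgroup of finite index that is conjugate into a standard one.

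The short subgroups mark the vertex groups, so the construction continues down the hierarchy. Altogether it produces finitely many subgroups.

\begin{lemma}\label{overlap}
There is $\Delta$ such that distinct marked lines have intersection of diameter at most $\Delta$.
\end{lemma}

\begin{proof}
If two marked lines have a long common segment, then translations along them with the same bounded translation length agree on a long segment. In the acylindrical case these translations are equal. In the terminal case we choose them in a subgroup of finite index of $H/Z$ that acts freely, and again they are equal. Hence the lines coincide.
\end{proof}

\section{Distortion of abelian subgroups}

\subsection{Weights}

Fix a balanced group $D\in\K$ and a marking of it. Call a subgroup isomorphic to $\Z$ or $\Z^2$ \emph{relevant} if it is commensurable with a conjugate of one of the subgroups produced in Subsection \ref{markings}.

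\begin{lemma}\label{weight}
There are $0<\epsilon\le1$ and a conjugation-invariant function $\varphi\ge0$ on the union of the relevant subgroups with the following properties. On each relevant subgroup $A$ we have $\varphi(a^{-1})=\varphi(a)$ and $\varphi(ab)\le\varphi(a)+\varphi(b)$, and $\varphi(a)$ lies between two positive multiples of $|a|_A^{\epsilon}$.
\end{lemma}

\begin{proof}
Choose a finite union of conjugacy classes of classes, and call its members \emph{special}. We require it to contain the fibre classes of the terminal groups, the classes of relevant cyclic groups, and at least two classes in each relevant plane.

For each of these conjugacy classes fix an element $y$ representing it. Put $\omega(g)=|m/n|$ if $g^n$ is conjugate to $y^m$. This is well defined because $D$ is balanced. Put $\varphi(g)=\omega(g)^\epsilon$ for elements of special classes, and $\varphi(1)=0$.

Now let $A$ be a relevant torus, written additively. By Lemma \ref{comm}(c), the special classes determine finitely many lines in $A\otimes\Q$, and $\omega$ extends to these lines by homogeneity. Define
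\[
\varphi(v)=\inf\Big\{\sum_i\omega(v_i)^\epsilon\ :\ v=\sum_i v_i,\ \text{each $v_i$ lies on a special line}\Big\}.
\]
This function is symmetric, subadditive and comparable with $\|v\|^\epsilon$.

We check that the two definitions agree on a special line $L$ when $\epsilon$ is small. Let $v\in L$. Since $t\mapsto t^\epsilon$ is subadditive, it is enough to consider sums with one summand on each special line. Let $v_0$ be the summand on $L$, and put $u=v-v_0\in L$.

Suppose that $u\ne0$. The largest of the other summands has norm at least a fixed multiple of $\|u\|$. Its component transverse to $L$ must be cancelled by the remaining summands. So at least two summands outside $L$ satisfy $\omega(v_i)\ge\eta\,\omega(u)$, where $\eta>0$ depends only on the conjugacy class of the plane. There are finitely many such conjugacy classes, so we can choose $\epsilon$ with $2\eta^\epsilon\ge1$ for all of them. Then
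\[
\sum_i\omega(v_i)^\epsilon\ge\omega(v_0)^\epsilon+\omega(u)^\epsilon\ge\omega(v)^\epsilon .
\]
The same conclusion is clear if $u=0$.

An element that lies in two planes belongs to a fibre class by Lemma \ref{comm}(a), and so is special. Therefore $\varphi$ is well defined. It is conjugation-invariant by construction.
\end{proof}

\subsection{Words with large letters}

Let $H$ be a group in the hierarchy, with its marking and a finite generating set. We consider words whose letters are generators or arbitrary elements of marked subgroups. The \emph{length} of such a word $w$ is the number of letters. Its \emph{weight} $\|w\|$ is the sum of the values of $\varphi$ on the letters of the second kind. A word in the generators alone is \emph{ordinary}.

In the next lemma it is essential that the coefficient of $\|w\|$ is exactly $1$, because the estimate will be applied many times in succession.

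\begin{lemma}\label{main}
There is a polynomial $p$ with the following property. If a word $w$ of length $n$ represents an element $b$ of a marked subgroup of $H$, then
\[
\varphi(b)\le\|w\|+p(n).
\]
\end{lemma}

\begin{proof}
We use induction up the hierarchy, and write $\mathrm{poly}(n)$ for polynomials that do not depend on $w$.

Every element $a$ of a marked subgroup has the form $ga'g^{-1}t$, where $a'$ is in a standard marked subgroup and $g,t$ come from a finite set. By Lemma \ref{weight}, $\varphi(a)-\varphi(a')$ is bounded. So we may assume that the marking is standard. We speak of long and short letters accordingly.

\emph{Step 1: $w$ has no long letters, and $b$ is in a short subgroup.}

Suppose that $H$ is terminal. Since $Z$ is normal, we can move all short letters to the left, possibly inverting them. What remains is an ordinary word of length at most $n$ representing an element of $Z$. By (G1), $Z$ is undistorted. Hence $\varphi(b)\le\|w\|+O(n)$.

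Suppose that $H$ is not terminal. Rewrite $w$ as a path of length $O(n)$ in the graph of groups, based at the vertex whose group contains $b$. Reduce it by removing subwords $eu\bar e$, where $e$ is an edge and $u$ is a word over a vertex group representing an element of the edge group. We replace such a subword by one letter from the marked subgroup of the edge group and an ordinary word of bounded length.

By the induction hypothesis, each replacement increases the weight by at most $\mathrm{poly}(n)$. There are $O(n)$ replacements, and the length remains $O(n)$. We end with a word over one vertex group and apply the induction hypothesis once more.

\emph{Step 2: long letters on distinct lines.}

A letter from $A_j$ preceded by the prefix $g$ is said to \emph{lie on} the line $g\ell_j$. Suppose that the long letters of $w$ lie on pairwise distinct lines. Suppose also that one of the following holds:
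\begin{itemize}
\item[(i)] $w$ represents an element of a short subgroup;
\item[(ii)] $w$ represents an element of $\Stab(\ell_j)$, and none of its letters lies on $\ell_j$.
\end{itemize}

Let $a$ be a long letter, lying on $\ell$. Project the vertices $go$, where $g$ runs over the prefixes of $w$, to $\ell$. Generators and short letters move the projection a bounded distance. So do the long letters other than $a$, by Lemma \ref{overlap}. In both cases (i) and (ii), the projections of $o$ and $wo$ are a bounded distance apart. Therefore $a$ moves $o$ by $O(n)$.

It follows that $a=za'$, where $z\in Z$ and $a'$ has length $O(n)$ in the long subgroup containing $a$. Then $\varphi(z)\le\varphi(a)+O(n)$. Doing this for all long letters, we rewrite $w$ as a word $w'$ without long letters, of length $O(n^2)$ and weight at most $\|w\|+O(n^2)$. In case (i), Step 1 now gives the required estimate.

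In case (ii), write the element represented by $w$ as $bt$, where $b\in A_j$ and $t$ is one of finitely many coset representatives. The element $b$ moves $o$ by $O(n^2)$. So $b=zb'$, where $z\in Z$ and $b'$ has length $O(n^2)$ in $A_j$. If $Z\ne1$, apply Step 1 to the word $w't^{-1}b'^{-1}$, which represents $z$. Whether or not $Z$ is trivial, we obtain
\begin{equation}\label{line}
\varphi(b)\le\|w\|+\mathrm{poly}(n).
\end{equation}

\emph{Step 3: the general case.}

Suppose that two long letters lie on the same line. Choose such a pair with the shortest subword between them. We get a subword $aua'$ with $a,a'\in A_j$, in which $u$ satisfies the assumptions of Step 2(ii). Write $u=b_1t$ as in \eqref{line}, and replace $aua'$ by the single letter $ab_1(ta't^{-1})\in A_j$ followed by $t$.

By \eqref{line} and Lemma \ref{weight}, the weight increases by at most $\mathrm{poly}(n)$. The number of long letters decreases, and the length increases by a bounded amount. After at most $n$ such replacements, the long letters lie on distinct lines and the length is still $O(n)$.

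If $b$ is in a short subgroup, we finish by Step 2(i). Let $b\in A_j$. If no letter lies on $\ell_j$, we finish by \eqref{line}. Otherwise $w=u_1au_2$, where $a$ is the only letter on $\ell_j$. Both $u_1$ and $u_2$ then satisfy the assumptions of Step 2(ii). Apply \eqref{line} to them and use subadditivity on $A_j$.
\end{proof}

\begin{proposition}\label{poly}
In a balanced group $D\in\K$, all small subgroups are at most polynomially distorted, and the Dehn function is bounded by a polynomial.
\end{proposition}

\begin{proof}
Given a small subgroup, mark an abelian subgroup $A$ of finite index in it. If $a\in A$ is represented by an ordinary word of length $n$, then $\varphi(a)\le p(n)$ by Lemma \ref{main}. By Lemma \ref{weight}, $|a|_A=O(p(n)^{1/\epsilon})$.

For the Dehn function we use induction on the hierarchy. Terminal groups have at most quadratic Dehn functions by (G1). For a graph of groups, reduce an ordinary word $w$ of length $n$ representing $1$ as in Step 1. This time, spell each element of an edge group as a shortest word in the generators of that edge group.

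Each such element is represented by a subword of $w$, so its spelling has polynomial length. Thus each of the $O(n)$ reductions uses one relation of polynomial length in a vertex group and polynomially many edge relations. The total area is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dehn}]
One-relator groups with torsion are hyperbolic \cite{Ne}, so let $G$ be torsion-free.

Suppose that $G$ contains no $BS(m,n)$ with $|m|\ne|n|$. Then it is balanced, and its peripheral subgroups have polynomial Dehn functions by Theorem \ref{km} and Proposition \ref{poly}. A group hyperbolic relative to subgroups with polynomial Dehn functions has a polynomial Dehn function \cite{Os1}.

The converse is due to Gersten \cite{Ge}: a group with a finite aspherical presentation that contains $BS(m,n)$, $|m|\ne|n|$, has at least exponential Dehn function. Torsion-free one-relator groups have such presentations \cite{LS}.
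\end{proof}

\section{Finite quotients}

\subsection{Lattice systems from periodic quotients}

\begin{lemma}\label{nec}
A residually periodic group $D\in\K$ has a lattice system.
\end{lemma}

\begin{proof}
Let $c$ be a branching class and $V=V_c$. By Lemma \ref{comm}(a), $V$ is a GBS group, and there are finitely many such $c$ up to conjugacy. Every periodic quotient of $V$ factors through a finite graph of finite groups, whose fundamental group is residually finite. So $V$ is residually finite. It contains two planes, so $c$ is balanced by (G2). Let $Z$ be the kernel from (G1).

The group $V/Z$ acts faithfully, properly and minimally on a tree with more than two ends. Hence it has no nontrivial abelian normal subgroup. It has finitely many conjugacy classes of nontrivial elliptic elements $xZ$. For each of them choose $v\in V$ with $[x,vxv^{-1}]\ne1$. Do this for one $c$ in each conjugacy class. Choose a normal subgroup $N$ of $D$ that contains none of these finitely many commutators and has periodic quotient.

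If $xz\in N$ with $z\in Z$, then the image of $x$ in $V/(N\cap V)$ lies in an abelian normal subgroup. This would give $[x,vxv^{-1}]\in N$. Therefore every elliptic element of $N\cap V$ lies in $Z$.

Let $\Lambda_\tau$ be the intersection of $N$ with the maximal torus in $E_\tau$. It belongs to $\tau$, and the choice is equivariant. Suppose that distinct tori $\Lambda_\tau$ and $\Lambda_{\tau'}$ meet nontrivially. Their intersection belongs to a branching class $c$. The kernel $Z$ for $c$ lies in the maximal tori of both $E_\tau$ and $E_{\tau'}$. So the maximal cyclic subgroups of $\Lambda_\tau$ and $\Lambda_{\tau'}$ in the class $c$ both equal $N\cap Z$. The intersection is therefore a direct summand of each.
\end{proof}

\subsection{Small cancellation over trees}

We write $\|r\|$ for the translation length of an isometry $r$ of a tree.

\begin{lemma}\label{sc}
For every $\Delta$ there is $L$ with the following property. Let $\Gamma$ act properly and cocompactly on a tree $T$. Consider finitely many orbits of lines, such that distinct lines meet in diameter at most $\Delta$. Suppose that each line $\ell$ is the axis of an element $r_\ell$ with $\|r_\ell\|\geq L$, and that $\langle r_{\gamma\ell}\rangle=\gamma\langle r_\ell\rangle\gamma^{-1}$ for all $\gamma$. Let $N$ be generated by all $r_\ell$. Then:
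\begin{itemize}
\item[(a)] for every vertex $x$ and every $1\neq\gamma\in N$, the segment $[x,\gamma x]$ contains a segment of some line $\ell$ of length at least $\|r_\ell\|-3\Delta$;
\item[(b)] $\Gamma/N$ is residually finite.
\end{itemize}
\end{lemma}

\begin{proof}
For large $L$ we can apply \cite[Proposition 6.23 and Theorem 5.3]{DGO}. They say that $N$ is a free product of some of the groups $\langle r_\ell\rangle$, and that every element of $N$ either lies in some $\langle r_\ell\rangle$ or is loxodromic on the cone-off of $T$. In particular $N$ acts freely on $T$, and $N\cap\Stab(\ell)=\langle r_\ell\rangle$.

Attach a 2-cell to the graph $T/N$ along $\ell/\langle r_\ell\rangle$ for each $N$-orbit of lines. The resulting complex $X$ is simply connected. Its pieces lift to intersections of distinct lines, so they have length at most $\Delta$. Thus $X$ satisfies $C'(1/6)$ if $L>6\Delta$. Part (a) is Greendlinger's lemma \cite{LS} applied to the image of $[x,\gamma x]$.

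The group $\Gamma/N$ acts properly and cocompactly on $X$, so it is hyperbolic. It preserves Wise's walls in $X$, and acts properly and cocompactly on the dual CAT(0) cube complex \cite{W2}. By \cite{Ag} it is virtually special, and hence residually finite.
\end{proof}

\subsection{Finite quotients from lattice systems}

Let $D\in\K$ be a balanced group with a lattice system. If a class $c$ lies in a plane $\tau$, let $Z_c$ be the maximal cyclic subgroup of $\Lambda_\tau$ in the class $c$. It does not depend on $\tau$, by the definition of a lattice system. If $c$ lies in no plane, then $V_c$ is cyclic by Lemma \ref{comm}(a) and (G1), and we put $Z_c=V_c$.

From now on $n$ runs through the factorials. For a small subgroup $A$, let $A[n]$ be the group of $n$th powers in $Z_c$ or in $\Lambda_\tau$, whichever is commensurable with $A$. Put $1[n]=1$. For fixed $M$ and large $n$, the group $A[n/M]$ is defined in the same way and is a normal subgroup of finite index in $A$. This assignment is equivariant. Since $Z_c$ is a direct summand of $\Lambda_\tau$, for small subgroups $B\le A$ and large $n$ we have
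\begin{equation}\label{restrict}
B\cap A[n]=B[n].
\end{equation}

\begin{definition}
Let $H\le D$, and let $\A$ be a finite set of small subgroups of $H$. A sequence of epimorphisms $\pi_n\colon H\to H_n$ is \emph{adapted} to $\A$ if the following hold.
\begin{itemize}
\item[(A1)] $A\cap\ker\pi_n=A[n]$ for all $A\in\A$ and all large $n$.
\item[(A2)] For $A,A'\in\A\cup\{1\}$ and $h,h'\in H$ there is $M$ such that the following is true for all large $n$. If $a\in A$ and $a'\in A'$ satisfy $\pi_n(aha')=\pi_n(h')$, then $a_0ha_0'=h'$ for some $a_0\in aA[n/M]$ and $a_0'\in a'A'[n/M]$.
\end{itemize}
\end{definition}

So (A2) says that every solution of the equation $aha'=h'$ in $H_n$ is close to an exact solution. With $A=A'=1$, it says that every nontrivial element of $H$ survives in $H_n$ for large $n$.

\begin{lemma}\label{systems}
\begin{itemize}
\item[(a)] Property {\rm(A2)} extends to finite systems of such equations. Different equations may be taken in different groups with adapted sequences, with shared unknowns ranging over common subgroups.
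\item[(b)] An adapted sequence remains adapted if we add to $\A$ a conjugate of a member, a small group commensurable with a member, or a nontrivial subgroup of a member.
\end{itemize}
\end{lemma}

\begin{proof}
Conjugating a member of $\A$, or splitting it into cosets of a subgroup of finite index, only changes the constants $h,h'$. This gives (A2) for conjugates and commensurable groups. For a finite extension of a member, (A1) then follows from (A2).

For (a), we may therefore assume that the unknowns range over free abelian groups. The exact solutions of the $i$th equation form a set $X_i\subseteq\Z^m$ that is empty or is a coset of a subgroup. By (A2), a solution in the quotients is congruent modulo $n/M$ to a point of each $X_i$, for a suitable constant $M$.

The conditions $x\in X_i$ together form a fixed system of linear equations over $\Z$, with auxiliary unknowns. Put it in Smith normal form. We see that for large $n$ every solution modulo $n/M$ is congruent modulo $n/M'$ to an exact solution, where $M'$ is another constant. This proves (a).

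For a subgroup $B$ of a member, add the linear condition $a\in B$ to the system and use \eqref{restrict}.
\end{proof}

\begin{proposition}\label{suff}
Every group $H$ in the hierarchy of $D$, with any marking, has an adapted sequence of finite quotients. In particular $D$ is residually finite.
\end{proposition}

\begin{proof}
We use induction up the hierarchy. By Lemma \ref{systems}(b), we may assume that the marking is standard.

It is enough to find an adapted sequence with residually finite groups $H_n$. Indeed, the marked subgroups have finite images in $H_n$. So we can pass to a finite quotient of $H_n$ that is injective on the image of the set of all products $aha'$ with $|h|\le n$ and $a,a'$ in marked subgroups. This preserves (A1) and (A2).

We first construct quotients $\Gamma_n$ of $H$ acting properly and cocompactly on trees $T_n$, and then apply Lemma \ref{sc}.

\emph{Step 1: $H$ is terminal.}

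Put $\Gamma_n=H/Z[n]$ and $T_n=T$. The image of $A_j[n]$ is infinite cyclic, because $Z[n]$ is a direct summand of $A_j[n]$. Let $r_j$ generate it. The group $\langle r_j\rangle$ is normal in the stabilizer of $\ell_j$, and $\|r_j\|\to\infty$. By Lemma \ref{overlap}, Lemma \ref{sc} applies for large $n$.

\emph{Step 2: $H$ is not terminal.}

By induction and Lemma \ref{systems}(b), the vertex groups have sequences of finite quotients adapted to their markings and to the incident edge groups. By (A1), these quotients agree on the edge groups. So they form a graph of finite groups. Let $\Gamma_n$ be its fundamental group and $T_n$ its tree. Denote both natural maps $H\to\Gamma_n$ and $T\to T_n$ by $f_n$.

By (A2), a fixed reduced path in the graph of groups remains reduced for large $n$. Hence $f_n$ is eventually injective on every finite subtree. By periodicity, it maps each $\ell_j$ onto a line.

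We claim that $(f_n)$ is adapted to the short subgroups. Property (A1) is inherited from the vertex groups. Let $A,A'$ be short, and write $h,h'$ as reduced paths between the corresponding vertices, with vertex entries $h_i,h_i'$. By the normal form theorem, $aha'=h'$ holds exactly when the two paths have the same edges and
\[
ah_0=h_0'x_1,\qquad x_1h_1=h_1'x_2,\qquad\dots,\qquad x_mh_ma'=h_m'
\]
for some elements $x_i$ of the edge groups. This is true both in $H$ and, for large $n$, in $\Gamma_n$. So the claim follows from Lemma \ref{systems}(a).

Now let $\sigma,\sigma'$ be fixed oriented segments in $T$, and let $e$ be the first edge of $\sigma$. An element carries $\sigma$ to $\sigma'$ exactly when it does so on the first and the last edges. This is an equation of the form $aha'=h'$, with unknowns in two edge stabilizers. By the claim and Lemma \ref{systems}(b), there is $M$ such that for large $n$
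\begin{equation}\label{segments}
\gamma f_n(\sigma)=f_n(\sigma')\quad\Longrightarrow\quad
\gamma\in f_n\big(g\,H_e[n/M]\big)\ \text{ for some $g\in H$ with $g\sigma=\sigma'$}.
\end{equation}

Choose $R>\max(\Delta,\kappa)$. Up to the action of the $A_j$, the lines $\ell_j$ contain finitely many segments of length $R$. Apply \eqref{segments} to all pairs of them. This gives a constant $M_0$ with the following two properties for large $n$.
\begin{itemize}
\item The pointwise stabilizer in $\Gamma_n$ of a segment of length $R$ in $f_n(\ell_j)$ has order at most $M_0$.
\item If $\gamma$ carries such a segment into $f_n(\ell_i)$, then $i=j$, and $\gamma$ agrees on that segment with an element of $f_n(A_j)$.
\end{itemize}

Let $y$ generate $f_n(A_j)$. Fix a vertex of $f_n(\ell_j)$. Let $\Phi_k$ be the pointwise stabilizer of the segment of length $R+k\|y\|$ that starts at this vertex and goes in the direction of $y$. Then
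\[
\Phi_{k+1}=\Phi_k\cap y\Phi_ky^{-1},\qquad |\Phi_0|\le M_0 .
\]
So $\Phi_{k+1}=\Phi_k$ for some $k\le M_0$. For this $k$, the element $y$ normalizes $\Phi_k$, and hence $\Phi_k$ fixes the whole line. The same argument applies in the direction of $y^{-1}$.

It follows that distinct translates of the lines $f_n(\ell_j)$ meet in diameter at most $R+M_0\max_j\|y\|$, a bound independent of $n$. It also follows that the stabilizer of $f_n(\ell_j)$ is $\Phi\rtimes\langle y\rangle$ with $|\Phi|\le M_0$.

Let $r_j$ generate $f_n(A_j[n])$. For large $n$ it is a power of $y$ with exponent divisible by $M_0!$, so it is central in this stabilizer. Also $\|r_j\|\to\infty$. Thus Lemma \ref{sc} applies for large $n$.

\emph{Step 3: the quotients $H_n$ are adapted.}

In both cases let $H_n=\Gamma_n/N_n$, where $N_n$ is the normal closure of the elements $r_j$. It is residually finite by Lemma \ref{sc}(b).

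Every element of $A_j$ can be multiplied by an element of $A_j[n]$ so that it moves the base vertex of $T_n$ by at most $\|r_j\|/2+O(1)$. Call the result \emph{centred}. By Lemma \ref{sc}(a), a centred element or an element of a short subgroup lies in $N_n$ only if it is trivial in $\Gamma_n$. This gives (A1).

Suppose that $aha'=h'$ in $H_n$. We show that, after changing $a$ and $a'$ by elements of $A[n]$ and $A'[n]$, this equation holds in $\Gamma_n$. Call the equation \emph{collinear} if $A=A'=A_j$ and $h\in\Stab(\ell_j)$. In that case $aha'=(a\cdot ha'h^{-1})h$, and we change $a$ so that $a\cdot ha'h^{-1}$ is centred. In all other cases we centre those of $a,a'$ that are long.

Put $\gamma=aha'h'^{-1}$. The segment from the base vertex to its image under $\gamma$ is covered by a set of bounded length and at most two segments. Each of these two lies on a translate of some line $\ell_j$ in $T_n$ and has length at most $\|r_j\|/2+O(1)$. If there are two of them, their lines are distinct for large $n$. So the segment meets each line $\ell$ in length at most $\|r_\ell\|/2+O(1)$. By Lemma \ref{sc}(a), $\gamma=1$ in $\Gamma_n$ for large $n$.

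If $H$ is terminal, the equation now holds in $H$ modulo $Z[n]$. The error can be absorbed in $a$ or $a'$, unless $A=A'=1$, in which case it is trivial for large $n$. This proves (A2).

Let $H$ be non-terminal. In the collinear case, the element $a\cdot ha'h^{-1}$ of the cyclic group $A_j$ equals $h'h^{-1}$ in $\Gamma_n$. So it has bounded translation length and belongs to a fixed finite set. For large $n$ the equation therefore holds in $H$.

In the other cases, suppose that $a$ is long, and project to its axis in $T_n$. The elements $h$, $a'$ and $h'$ contribute a bounded amount to the projection, since $a'$ is either short or lies on another line. So $a$ belongs to a fixed finite set. The same is true of $a'$ if it is long. Treat these finitely many values as constants. What remains is an equation with unknowns in short subgroups, and (A2) follows from the claim in Step 2.
\end{proof}

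\begin{proof}[Proof of Theorem \ref{rf}]
$(1)\Rightarrow(2)$. Hyperbolic groups are residually periodic \cite{Ol}.

$(2)\Rightarrow(3)$. By Lemma \ref{nec}, each peripheral subgroup has a lattice system. Every torus of $G$ is conjugate into a peripheral subgroup, and these form a malnormal family. So the conjugates of these systems form a lattice system in $G$. We have not used the assumption on $BS(1,n)$.

$(3)\Rightarrow(4)$. A lattice system in $G$ restricts to one in each peripheral subgroup $D$. We show that $D$ is balanced. If a class $c$ lies in a plane, then $V_c$ normalizes $Z_c$, so $c$ is balanced. If $c$ were unbalanced, then by Lemma \ref{comm}(a) and (G2) the GBS group $V_c$ would contain some $BS(m,n)$ with $|m|\ne|n|$. By assumption $|m|,|n|\ge2$, so this subgroup contains a torus. The fibre class $c$ lies in every torus of $V_c$, a contradiction. Now Proposition \ref{suff} applies.

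$(4)\Rightarrow(1)$. Apply the Dehn filling theorem \cite{Os2} to normal subgroups of finite index in the peripheral subgroups. The quotients are hyperbolic, and any given nontrivial element survives in one of them.

Finally, if $G$ is not hyperbolic relative to proper subgroups, then $G$ is its own peripheral subgroup, and (4) says that $G$ is residually finite.
\end{proof}

\section{What if the group is not balanced? Some open questions}

Unbalanced subgroups need not be visible in the shape of the relator. Question 4.2 of \cite{SS} asks whether certain HNN extensions $H(k,i,w)$ of free groups are all residually finite. The answer is negative already for
\[
H(2,1,w)=\langle a_1,a_2,t\mid ta_1t^{-1}=w,\ twt^{-1}=a_2\rangle,\qquad w=a_1^{-1}(a_2a_1^{-1})^2 .
\]
Put $z=a_2a_1^{-1}$ and $s=w^{-1}t$. Then $z^2=a_1w$ and $z^3=a_2w$, so $sz^2s^{-1}=z^3$. In a finite quotient $z$ therefore has odd order, and $szs^{-1}$ is a power of $z$. Hence $[z,szs^{-1}]$ dies in every finite quotient.

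On the other hand, the base group is free on $a_1,z$, and the associated subgroups are $\langle a_1,z^2\rangle$ and $\langle a_1^{-1}z^2,za_1\rangle$. Abelianizing shows that neither contains a conjugate of $z$. By Britton's lemma, $[z,szs^{-1}]\ne1$.

The proof of Proposition \ref{suff} uses quotients in which the orders of marked elements are divisible by any given number. A subgroup $BS(1,n)$ with $|n|\ge2$ makes this impossible, because its base element has order coprime to $n$ in every finite quotient.

\begin{question}
Which one-relator groups containing $BS(1,n)$, $|n|\ge2$, have residually finite peripheral subgroups?
\end{question}

\begin{question}
Is a one-relator group residually finite whenever its peripheral subgroups are?
\end{question}

When there are no peripheral subgroups, the second question has a positive answer by \cite{OA2}. A positive answer in general, together with Theorem \ref{rf}, would show that a balanced one-relator group is residually finite if and only if it has a lattice system.

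\end{document}
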